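\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[bookmarksnumbered, colorlinks, plainpages]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[Coarse Quotients of the Classical Sequence Spaces]{Coarse Quotients of the Classical Sequence Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $1<p<\infty$ every Banach space that is a coarse or uniform quotient of $\ell_p$ is isomorphic to a linear quotient of $\ell_p$. This was known for $p\leq2$, and the remaining range completes the answer to a question of Bates, Johnson, Lindenstrauss, Preiss and Schechtman. The main step is that asymptotic upper estimates pass from a super-reflexive space to its coarse quotients. This fails for general spaces: every separable Banach space is a coarse and a uniform quotient of $c_0$. Every Lipschitz quotient of $c_0$, however, is a linear quotient of $c_0$.
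\end{abstract}
\maketitle

\section{Introduction}

A linear quotient mapping between Banach spaces does not enlarge balls too much, and it maps every ball onto a set containing a ball of proportional radius. Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{Bates} based the notions of Lipschitz and uniform quotient on these two properties, and Zhang \cite{Zhang} introduced their large scale counterpart. For Banach spaces the definitions can be put as follows. All our spaces are real, $B(x,r)$ is a closed ball, and $B_X$ is the closed unit ball of $X$.

\begin{definition}
A mapping $f:X\to Y$ between Banach spaces is a coarse quotient mapping if there are $L,C>0$ and $K\geq0$ such that
\begin{equation}\label{Q1}
\|f(x)-f(x')\|\leq L\|x-x'\|+K\qquad(x,x'\in X),
\end{equation}
and for all $x\in X$ and $y\in Y$ there is $x'\in X$ with
\begin{equation}\label{Q2}
\|x'-x\|\leq C\|y\|\quad\text{and}\quad\|f(x')-f(x)-y\|\leq K.
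\end{equation}
It is a Lipschitz quotient mapping if this holds with $K=0$. It is a uniform quotient mapping if it is uniformly continuous and for each $\epsilon>0$ there is $\delta>0$ with $B(f(x),\delta)\subset f(B(x,\epsilon))$ for all $x$. Accordingly, $Y$ is called a coarse, Lipschitz or uniform quotient of $X$.
\end{definition}

This agrees with the definition in \cite{Zhang}, by Proposition 2.2 and Lemma 3.2 there. A uniform quotient mapping between Banach spaces is a coarse quotient mapping \cite[Proposition 1.11 and Lemma 11.11]{BL}.

It was proved in \cite{Bates} that a uniform quotient of $L_p$, $1<p<\infty$, is isomorphic to a linear quotient of $L_p$, and the authors asked whether the same holds for $\ell_p$, $p\neq2$. Lima and Randrianarivony \cite{LR} gave a positive answer for $1<p<2$, by showing that $\ell_q$ is not a uniform quotient of $\ell_p$ when $1<p<q<\infty$. Zhang \cite{Zhang} extended these results to coarse quotients. The arguments for $\ell_p$ rest on Rolewicz's property ($\beta$), as do their refinements in \cite{DKLR,DKR,BZ,Zhang2}, and they say nothing about $q<p$. In that direction, Johnson, Lindenstrauss, Preiss and Schechtman \cite{JLPS1} showed by differentiation that $\ell_2$ is not a Lipschitz quotient of $\ell_p$ for $p>2$. To our knowledge it has remained undecided whether $\ell_q$ can be a uniform or coarse quotient of $\ell_p$ for $2\leq q<p$.

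We settle the question for all $p$, and also for $c_0$:
\begin{enumerate}
\item For $1<p<\infty$, every coarse quotient of $\ell_p$ is isomorphic to a linear quotient of $\ell_p$ (Theorem \ref{lp}).
\item Every separable Banach space is a coarse quotient and a uniform quotient of $c_0$ (Theorems \ref{c0coarse} and \ref{c0uniform}).
\item Every Lipschitz quotient of $c_0$ is isomorphic to a linear quotient of $c_0$ (Theorem \ref{c0lip}).
\end{enumerate}
The quotients of $\ell_1$, in any of these senses, are just the separable spaces. So all three kinds of nonlinear quotients of $c_0$ and $\ell_p$, $1\leq p<\infty$, are now identified.

In section 2 we prove an affine approximation lemma and use it to lift sequences through a coarse quotient mapping. Section 3 shows that asymptotic upper estimates pass to coarse quotients of super-reflexive spaces, which gives (1). The mappings in (2) are constructed in section 4. Section 5 contains the proof of (3), which shows that the construction is optimal at small scales.

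\section{Coarse quotient mappings and affine approximation}

By \cite[Theorem 2.3]{Bates}, a real Lipschitz function on a super-reflexive space is nearly affine on some ball of controlled radius. We need the affine approximant to retain a prescribed slope of the function, as derivatives do in the mean value theorem of Preiss \cite{Preiss}. The proof follows the scheme of \cite{Bates}, with a penalized difference quotient in place of the Lipschitz constant.

\begin{lemma}\label{affine}
Let $X$ be super-reflexive, $\Lambda\geq1$ and $\epsilon>0$. There is $\kappa>0$ with the following property. If $g:X\to\mathbb R$ is $\Lambda$-Lipschitz, $x,v\in X$, $\|v\|\leq\Lambda$ and $t>0$, then there are $z\in X$, $r\geq\kappa t$ and $x^*\in X^*$ such that
\begin{gather}
|g(z+h)-g(z)-x^*(h)|\leq\epsilon r\qquad(\|h\|\leq r),\label{aff1}\\
x^*(v)\geq\frac{g(x+tv)-g(x)}{t}-\epsilon.\label{aff2}
\end{gather}
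\end{lemma}

\begin{proof}
The statement is unaffected by renorming and rescaling, so we assume that $X$ is uniformly smooth, $\Lambda=1$ and $\epsilon<1/4$. It is enough to obtain the conclusion with $6\epsilon$ in place of $\epsilon$. By uniform smoothness there is an even integer $n$ such that
\begin{equation}\label{smooth}
\|u+k\|^2+\|u-k\|^2-2\|u\|^2\leq\epsilon^2/n\qquad(\|u\|\leq1,\ \|k\|\leq4/n).
\end{equation}
Put $\eta=\epsilon/n$ and $\varphi(w)=\|w-v\|^2/\epsilon$. For $s>0$ let
$$H(s)=\sup_{a,w\in X}\left\{\frac{g(a+sw)-g(a)}{s}-\varphi(w)\right\}.$$
Then $-1\leq H\leq2$, and cutting a segment into $m$ equal parts shows that $H(s)\leq H(s/m)$ for all $m\in\mathbb N$. Hence there is $s=tn^{-j}$, with $0\leq j\leq3/\eta$, such that
$$H(t)\leq H(s)\leq H(s/2)\leq H(s/n)\leq H(s)+\eta.$$
Choose $a$ and $w$ so that, with $\beta=H(s)+\varphi(w)$,
$$g(a+sw)-g(a)\geq s(\beta-\eta).$$
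The number $d=\|w-v\|$ satisfies $1+d-d^2/\epsilon\geq-2$, so $d\leq1$ and $\|w\|\leq2$. Let $x^*$ be a subgradient of $\varphi$ at $w$. By \eqref{smooth},
$$\varphi(w\pm k)\leq\varphi(w)\pm x^*(k)+\eta\qquad(\|k\|\leq4/n).$$

Set $z=a+sw/2$ and $r=2s/n$. Then $r\geq\kappa t$ with $\kappa=n^{-1-3/\eta}$. For $\|h\|\leq r$, the definition of $H(s/2)$, applied to the vectors $w\pm2h/s$, gives
\begin{align*}
g(z+h)-g(a)&\leq\tfrac s2(\beta+2\eta)+x^*(h),\\
g(a+sw)-g(z+h)&\leq\tfrac s2(\beta+2\eta)-x^*(h).
\end{align*}
So $g(z+h)-g(a)-x^*(h)$ lies between $\frac s2(\beta-4\eta)$ and $\frac s2(\beta+2\eta)$, and therefore
\begin{equation}\label{aff3}
|g(z+h)-g(z)-x^*(h)|\leq3s\eta=\tfrac32\epsilon r\qquad(\|h\|\leq r).
\end{equation}
In particular $\|x^*\|\leq2$.

Now cut $[a,a+sw]$ into $n$ equal parts. The increment of $g$ on each part is at most $\frac sn(\beta+\eta)$, and the increments add up to at least $s(\beta-\eta)$. So each of them is at least $\frac sn(\beta-2\epsilon)$. One of the parts is $[z,z+sw/n]$, and \eqref{aff3} yields $x^*(w)\geq\beta-5\epsilon$. Consequently
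$$x^*(v)\geq H(s)+d^2/\epsilon-2d-5\epsilon\geq H(t)-6\epsilon\geq\frac{g(x+tv)-g(x)}t-6\epsilon.\qedhere$$
\end{proof}

Let $f:X\to Y$ satisfy \eqref{Q1} and \eqref{Q2}. For $y^*\in B_{Y^*}$, $v\in X$ and $s>0$ define
$$D_s(y^*,v)=\sup\left\{\frac{y^*(f(x+tv)-f(x))}{t}:\ x\in X,\ t\geq s\right\}.$$
Note that
\begin{equation}\label{Dbound}
D_s(y^*,v)\leq L\|v\|+K/s\quad\text{and}\quad D_s(y^*,0)=0.
\end{equation}
This is a directional version of the norms that Godefroy, Kalton and Lancien \cite{GKL2} attach to a uniform homeomorphism. They compare these norms at different scales through the Gorelik principle, which is false for uniform quotient mappings \cite[Proposition 4.1]{Bates}. The next lemma takes its place.

\begin{lemma}\label{lift}
Let $X$ be super-reflexive and let $f:X\to Y$ satisfy \eqref{Q1} and \eqref{Q2}. For all $\Lambda\geq1$ and $\epsilon,s>0$ there is $S>0$ with the following property. Suppose that $v\in X$, $\|v\|\leq\Lambda$, that $y_n^*\to y^*$ weak$^*$ in $B_{Y^*}$, and that $y_n\in Y$, $\|y_n\|\leq a\leq\Lambda$. Then, after passing to a subsequence, there is a weakly null sequence $(u_n)$ in $X$ such that $\|u_n\|\leq2Ca$ and
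$$D_s(y_n^*,v+u_n)\geq D_S(y^*,v)+(y_n^*-y^*)(y_n)-\epsilon\qquad\text{for all }n.$$
\end{lemma}

\begin{proof}
Put $A=(C+1)\Lambda$ and $\delta=\epsilon/(4A+4)$. Let $\kappa$ be given by Lemma \ref{affine} for $\max\{L,\Lambda\}$ and $\delta$. Take $S$ so large that
$$\frac{\kappa S}A\geq s\quad\text{and}\quad\frac KS+\frac{3KA}{\kappa S}\leq\frac\epsilon4.$$
The function $g(x)=\inf_{x'}\{y^*(f(x'))+L\|x-x'\|\}$ is $L$-Lipschitz, and $y^*\circ f-K\leq g\leq y^*\circ f$. Apply Lemma \ref{affine} to $g$, $v$ and a pair $(x,t)$ which attains $D_S(y^*,v)$ up to $\delta$. We get $z$, $r\geq\kappa S$ and $x^*$ such that \eqref{aff1} holds with $\delta$ in place of $\epsilon$, and
$$x^*(v)\geq D_S(y^*,v)-2\delta-K/S.$$

Let $\tau=r/A\geq s$. By \eqref{Q2} there are $z_n\in X$ with
$$\|z_n-z\|\leq C\tau a\quad\text{and}\quad\|f(z_n)-f(z)-\tau y_n\|\leq K.$$
Pass to a subsequence along which $z_n$ converges weakly to some $z_\infty$, and set
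$$u_n=(z_n-z_\infty)/\tau,\qquad b=z_\infty-\tau v.$$
Then $(u_n)$ is weakly null, $\|u_n\|\leq2Ca$ and $z_n=b+\tau(v+u_n)$. The points $z_n$ and $b$ lie in $B(z,r)$, so
$$y^*(f(z_n)-f(b))\geq\tau x^*(v)+\tau x^*(u_n)-2\delta r-K.$$
Moreover,
$$(y_n^*-y^*)(f(z_n)-f(b))\geq\tau(y_n^*-y^*)(y_n)-2K+(y_n^*-y^*)(f(z)-f(b)).$$
The last term tends to zero because $b$ does not depend on $n$, and $x^*(u_n)\to0$. Adding the two inequalities and dividing by $\tau$, we obtain
$$D_s(y_n^*,v+u_n)\geq D_S(y^*,v)+(y_n^*-y^*)(y_n)-\tfrac34\epsilon-o(1).$$
It remains to discard finitely many terms.
\end{proof}

\section{Coarse quotient mappings and asymptotic upper estimates}

We measure upper estimates by the following quantity, a sequential form of the upper envelope of the asymptotic structure of Maurey, Milman and Tomczak-Jaegermann \cite{MMT}.

\begin{definition}
For $x$ in a Banach space $X$ put $\nu_X(x;\emptyset)=\|x\|$. For positive numbers $a_1,\dots,a_m$ put
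$$\nu_X(x;a_1,\dots,a_m)=\sup\,\limsup_{n\to\infty}\nu_X(x+u_n;a_2,\dots,a_m),$$
where the supremum is over all weakly null sequences $(u_n)$ with $\|u_n\|\leq a_1$.
\end{definition}

Clearly $\nu_X(0;\lambda a)=\lambda\nu_X(0;a)$ for $\lambda>0$ and $a=(a_1,\dots,a_m)$. If $X$ is an $\ell_p$-sum of finite-dimensional spaces, then induction on $m$ gives
\begin{equation}\label{nulp}
\nu_X(x;a)\leq\Big(\|x\|^p+\sum_{i=1}^ma_i^p\Big)^{1/p}.
\end{equation}
Asymptotic upper $\ell_p$-estimates are known to be invariant under coarse Lipschitz equivalences \cite{CFL}. For super-reflexive spaces the next theorem extends this to quotients, and to arbitrary upper estimates.

\begin{theorem}\label{main}
Let $X$ be super-reflexive and let $f:X\to Y$ be a coarse quotient mapping satisfying \eqref{Q1} and \eqref{Q2}. Then for every finite sequence $a$ of positive numbers,
$$\nu_Y(0;a)\leq2LC\,\nu_X(0;a).$$
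\end{theorem}

\begin{proof}
By \cite[Theorem 3.4]{Zhang}, $Y$ is isomorphic to a linear quotient of an ultrapower of $X$, so $Y$ is reflexive. We prove the following claim by induction on $m\geq0$.

\smallskip
\emph{For all $\Lambda\geq1$ and $\epsilon>0$ there is $S>0$ such that, whenever $y\in Y$, $a\in(0,\Lambda]^m$ and $\beta<\nu_Y(y;a)$, some $y^*\in B_{Y^*}$ satisfies}
\begin{equation}\label{claim}
y^*(y)+L\,\nu_X(v;2Ca)\geq\beta+D_S(y^*,v)-\epsilon\qquad(v\in X,\ \|v\|\leq\Lambda).
\end{equation}
The theorem follows on taking $y=0$ and $v=0$.

For $m=0$, let $y^*$ norm $y$ and use \eqref{Dbound} with $S>K/\epsilon$. Suppose that the claim holds for $m-1$, and let $s$ be the number it provides for $(2C+1)\Lambda$ and $\epsilon/2$. Let $S$ be given by Lemma \ref{lift} for $\Lambda$, $\epsilon/2$ and $s$.

Given $y$, $a$ and $\beta$, write $a'=(a_2,\dots,a_m)$. There is a weakly null sequence $(y_n)$ with $\|y_n\|\leq a_1$ and $\nu_Y(y+y_n;a')>\beta$ for all $n$. Let $y_n^*\in B_{Y^*}$ be the functional that the inductive hypothesis assigns to $y+y_n$, $a'$ and $\beta$. Passing to a subsequence, we may assume that $y_n^*\to y^*$ weak$^*$.

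Fix $v$ with $\|v\|\leq\Lambda$, and take a further subsequence and $(u_n)$ as in Lemma \ref{lift}, with $\|u_n\|\leq2Ca_1$. Since $\|v+u_n\|\leq(2C+1)\Lambda$,
\begin{align*}
y_n^*(y+y_n)+L\,\nu_X(v+u_n;2Ca')&\geq\beta+D_s(y_n^*,v+u_n)-\epsilon/2\\
&\geq\beta+D_S(y^*,v)+(y_n^*-y^*)(y_n)-\epsilon.
\end{align*}
The term $y_n^*(y_n)$ cancels, leaving
$$y_n^*(y)+y^*(y_n)+L\,\nu_X(v+u_n;2Ca')\geq\beta+D_S(y^*,v)-\epsilon.$$
Taking the upper limit gives \eqref{claim}.
\end{proof}

Recall that $Y$ is of type $p$-Banach--Saks if there is $M$ such that every weakly null sequence in $B_Y$ has a subsequence $(y_n)$ with $\|\sum_{n=1}^ky_n\|\leq Mk^{1/p}$ for all $k$.

\begin{corollary}\label{BS}
Let $1<p<\infty$ and let $Y$ be a coarse quotient of a super-reflexive $\ell_p$-sum of finite-dimensional spaces. Then $Y$ is of type $p$-Banach--Saks, and $\ell_q$ does not isomorphically embed into $Y$ for any $q\in[1,\infty)$ other than $p$. In particular, $\ell_q$ is a coarse quotient of $\ell_p$ only if $q=p$.
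\end{corollary}

\begin{proof}
By Theorem \ref{main} and \eqref{nulp} there is $M$ with $\nu_Y(0;1,\dots,1)<Mm^{1/p}$ for all $m$, where $1$ is repeated $m$ times. Let $(y_n)$ be weakly null in $B_Y$. Choosing indices one after another, we find in every infinite subset of $\mathbb N$ an $m$-element set $A$ with
\begin{equation}\label{good}
\Big\|\sum_{n\in A}y_n\Big\|<M|A|^{1/p}.
\end{equation}
Ramsey's theorem now gives infinite sets $\mathbb M_1\supset\mathbb M_2\supset\cdots$ such that \eqref{good} holds for all nonempty $A\subset\mathbb M_j$ with $|A|\leq2^j$. Pick $n_1<n_2<\cdots$ with $n_j\in\mathbb M_j$. For $k\geq2$, separating the terms of index $j<\lceil\log_2k\rceil$ from the others gives
$$\Big\|\sum_{j=1}^ky_{n_j}\Big\|\leq\log_2k+Mk^{1/p}\leq M'k^{1/p},$$
where $M'$ depends only on $M$ and $p$.

This excludes $\ell_q$ for $1<q<p$. The case $q=1$ is excluded by the reflexivity of $Y$, and the case $q>p$ is \cite[Corollary 4.5]{Zhang}.
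\end{proof}

To pass to linear quotients we use a theorem of Johnson \cite{Johnson}: \emph{for $2<p<\infty$, a linear quotient of $L_p$ which is of type $p$-Banach--Saks is isomorphic to a linear quotient of $\ell_p$.} It has been put to the same use for uniform homeomorphisms, for instance in \cite{GKL2}.

\begin{theorem}\label{lp}
Let $1<p<\infty$. For a Banach space $Y$ the following are equivalent:
\begin{enumerate}
\item[(i)] $Y$ is isomorphic to a linear quotient of $\ell_p$;
\item[(ii)] $Y$ is a Lipschitz quotient of $\ell_p$;
\item[(iii)] $Y$ is a uniform quotient of $\ell_p$;
\item[(iv)] $Y$ is a coarse quotient of $\ell_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Only (iv)$\Rightarrow$(i) needs proof. For $p\leq2$ it is contained in \cite[Corollaries 3.5 and 4.6]{Zhang}. Let $p>2$. As $\ell_p$ is a linear quotient of $L_p$, the space $Y$ is a coarse quotient of $L_p$, hence is isomorphic to a linear quotient of $L_p$ by \cite[Corollary 3.6]{Zhang}. It is of type $p$-Banach--Saks by Corollary \ref{BS}, so Johnson's theorem applies.
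\end{proof}

\section{Coarse and uniform quotients of $c_0$}

The space $c_0$ has the best possible upper estimates, $\nu_{c_0}(0;a)=\max a_i$. Nevertheless, we show that every separable Banach space is a coarse quotient of it. Johnson, Lindenstrauss, Preiss and Schechtman \cite{JLPS2} proved such a universality, for Lipschitz quotients, of every separable space containing $\ell_1$. By Theorem \ref{c0lip} below, their conclusion is false for $c_0$.

Our construction exploits the failure of Lemma \ref{affine} outside the super-reflexive class, which was detected in \cite[Proposition 2.4]{Bates} by means of averages. The mean of the coordinates on $\ell_\infty^k$ can be made constant on a net of unit balls at almost no cost in the Lipschitz constant. On these balls we are then free to insert arbitrary vectors of the target space.

\begin{lemma}\label{flat}
Let $0<\delta\leq1/2$. There are $k\in\mathbb N$, a set $Z\subset(6\mathbb Z)^k$ containing $0$, and a $(1+\delta)$-Lipschitz function $\pi:\ell_\infty^k\to\mathbb R$ with the following properties, where $Ex$ is the mean of the coordinates of $x$.
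\begin{enumerate}
\item[(i)] $\pi(0)=0$, and $|\pi(x)-Ex|\leq2$ for all $x$.
\item[(ii)] $\pi$ is constant on $B(z,1)$ for each $z\in Z$.
\item[(iii)] For each $x$ there is $z\in Z$ with $\|z-x\|\leq12$ and $|\pi(z)-Ex|\leq\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take an integer $N\geq5/\delta^2$. Let $\Omega$ be the set of $N$-periodic sequences $\omega\in\{0,1\}^{\mathbb Z}$ with $\omega_0=0$. We work in $\ell_\infty(\Omega)$, so that $k=2^{N-1}\geq12/\delta$. For $i\in\mathbb Z$ let
\begin{align*}
G_i&=\{z:\ z(\omega)\in6\omega_i+12\mathbb Z\text{ for all }\omega\in\Omega\},\\
Z_i&=\{z\in G_i:\ |Ez-i\delta|\leq\delta\},
\end{align*}
and put $Z=\bigcup_iZ_i$. Note that $0\in Z_0$.

Let $z\in Z_i$ and $z'\in Z_j$ with $i\neq j$. If $i\not\equiv j\pmod N$, the integer-valued function $d=(z-z')/6$ is odd on exactly half of $\Omega$. At least half of its values are thus at most $\max d-1$, so $\max d\geq Ed+1/2$. The same applies to $-d$, whence
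$$\|z-z'\|\geq|E(z-z')|+3\geq|i-j|\delta+2.$$
If $i\equiv j\pmod N$, then $|i-j|\geq N$ and
$$\|z-z'\|\geq|i-j|\delta-1\geq\frac{|i-j|\delta}{1+\delta}+2.$$
Therefore the function equal to $i\delta$ on $\bigcup_{z\in Z_i}B(z,1)$, for every $i$, is well defined and $(1+\delta)$-Lipschitz. It differs from $E$ by at most $2$. Extend it to $\ell_\infty(\Omega)$ with the same Lipschitz constant and truncate the extension between $E-2$ and $E+2$. The resulting function $\pi$ satisfies (i) and (ii).

Given $x$, choose $i$ with $|i\delta-Ex|\leq\delta/2$. There are $z^-\leq x\leq z^+$ in $G_i$ with $z^+-z^-$ identically $12$. Pass from $z^-$ to $z^+$ by changing one coordinate at a time. Each change raises the mean by $12/k\leq\delta$, so we meet a point $z$ with $|Ez-Ex|\leq\delta/2$. Then $z\in Z_i$, and (iii) holds.
\end{proof}

For the rest of this section $Y$ is a separable Banach space. We use freely that $c_0(\ell_\infty^k)$, $c_0(c_0)$ and $\mathbb R\oplus_\infty c_0$ are linearly isometric to $c_0$.

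\begin{lemma}\label{step}
Let $g:c_0\to Y$ be $\Lambda$-Lipschitz, $1\leq\Lambda\leq2$, and let $0<\epsilon\leq1$. There are a norm one operator $Q:c_0\to c_0$ with a norm one linear right inverse, and a $(\Lambda+\epsilon)$-Lipschitz mapping $\tilde g:c_0\to Y$, such that
\begin{enumerate}
\item[(i)] $\|\tilde g(x)-g(Qx)\|\leq5$ for all $x$;
\item[(ii)] for all $x\in c_0$ and $y\in\frac14B_Y$ there is $x'\in B(x,13)$ with $\|\tilde g(x')-g(Qx)-y\|\leq\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{flat} with $\delta=\epsilon/3$. We define $Q$ and $\tilde g$ on $X=c_0(\ell_\infty^k)$. For $x=(x_n)\in X$ put
$$Qx=(Ex_n)_n\quad\text{and}\quad\Pi(x)=(\pi(x_n))_n.$$
Both belong to $c_0$, and repeating each coordinate $k$ times gives a right inverse of $Q$. The set $\mathcal Z=\{z\in X:\ z_n\in Z\text{ for all }n\}$ is $6$-separated. The mapping $g\circ\Pi$ is $(\Lambda+\epsilon)$-Lipschitz, differs from $g\circ Q$ by at most $4$, and is constant on $B(z,1)$ for each $z\in\mathcal Z$.

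Let $(e_m)$ be the unit vector basis of $X$ and let $(y_m)$ be dense in $B_Y$. The open balls $U_{z,m}$ with center $z+e_m/2$ and radius $1/4$, for $z\in\mathcal Z$ and $m\in\mathbb N$, are pairwise disjoint, and $U_{z,m}\subset B(z,1)$. Put $\tilde g=g\circ\Pi$ outside their union, and
$$\tilde g(x)=g(\Pi(z))+\big(\tfrac14-\|x-z-e_m/2\|\big)y_m\qquad(x\in U_{z,m}).$$
Then (i) holds. On the closure of each $U_{z,m}$ the mapping $\tilde g$ is $1$-Lipschitz, and on the boundary it agrees with $g\circ\Pi$. Splitting a segment at the points where it leaves the balls containing its endpoints, if any, we see that $\tilde g$ is $(\Lambda+\epsilon)$-Lipschitz.

Given $x$ and $y$, let $z_n=0$ if $\|x_n\|\leq\delta$, and otherwise let $z_n$ be the point that Lemma \ref{flat}(iii) assigns to $x_n$. Then $z\in\mathcal Z$, $\|z-x\|\leq12$ and $\|\Pi(z)-Qx\|\leq\delta$. Choose $m$ with $\|y_m/4-y\|\leq\delta$. The point $x'=z+e_m/2$ satisfies (ii).
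\end{proof}

The loss in the Lipschitz constant is arbitrarily small, while the numbers $5$, $13$ and $1/4$ are absolute. This allows us to iterate.

\begin{lemma}\label{chain}
For every $R\in\mathbb N$ there are $2$-Lipschitz mappings $f_0,\dots,f_R:c_0\to Y$, with $f_0=0$, such that for $0\leq j<R$:
\begin{enumerate}
\item[(i)] $\|f_{j+1}(x)-f_j(x)\|\leq5$ for all $x$;
\item[(ii)] for all $x\in c_0$ and $y\in\frac14B_Y$ there is $x'\in B(x,13)$ with $\|f_{j+1}(x')-f_j(x)-y\|\leq1/20$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\epsilon=\min\{1/R,1/20\}$ and $g_0=0$. Having obtained a $(1+j\epsilon)$-Lipschitz mapping $g_j$, $j<R$, let $Q_{j+1}$ and $g_{j+1}=\tilde g_j$ be given by Lemma \ref{step}. Put $P_R=I$, $P_j=Q_{j+1}P_{j+1}$ and $f_j=g_j\circ P_j$. Then
$$f_j=(g_j\circ Q_{j+1})\circ P_{j+1}\quad\text{and}\quad f_{j+1}=g_{j+1}\circ P_{j+1}.$$
Since $P_{j+1}$ has norm one and a norm one right inverse, (i) and (ii) follow from the corresponding parts of Lemma \ref{step}.
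\end{proof}

We now let one coordinate run through the index $j$. As in Ribe's example \cite{Ribe}, different summands of the space are in use at different distances from the origin.

\begin{theorem}\label{c0coarse}
For every separable Banach space $Y$ there is a $10$-Lipschitz mapping $F:c_0\to Y$ with $F(0)=0$ which satisfies \eqref{Q2} with $C=1000$ and $K=1$. In particular, $Y$ is a coarse quotient of $c_0$.
\end{theorem}

\begin{proof}
For $i\geq1$ let $R_i=100^i$, and let $f^i_0,\dots,f^i_{R_i}$ be given by Lemma \ref{chain}. Put $t_1=0$ and $t_{i+1}=t_i+R_i$. For $j=t_i+l$ with $0\leq l\leq R_i$, define $F_j:c_0(c_0)\to Y$ by
$$F_j(x)=f^i_l(x_i)+\Big(1-\frac l{R_i}\Big)f^{i-1}_{R_{i-1}}(x_{i-1}),$$
the second term being absent for $i=1$. The two formulas for $j=t_{i+1}$ agree, and every $F_j$ is $4$-Lipschitz. The values of $f^{i-1}_{R_{i-1}}$ have norm at most $5R_{i-1}=R_i/20$. So the second term changes by at most $1/20$ when $l$ increases by one, and $\|F_{j+1}(x)-F_j(x)\|\leq6$. Moving only the coordinate $x_i$, we find for all $j\geq0$, $x\in c_0(c_0)$ and $y\in\frac14B_Y$ a point $x'$ with
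\begin{equation}\label{move}
\|x'-x\|\leq13\quad\text{and}\quad\|F_{j+1}(x')-F_j(x)-y\|\leq1/8.
\end{equation}

Define $F$ on $\mathbb R\oplus_\infty c_0(c_0)$ by setting $F(\pm j,x)=F_j(x)$ and interpolating linearly in the first variable. Then $F$ is $10$-Lipschitz and $F(0)=0$.

We check \eqref{Q2} at a point $(t,x)$, and may assume that $t\geq0$. If $\|y\|\leq1$ there is no need to move. Otherwise put $y_*=F(t,x)+y$ and $j=\lfloor t\rfloor$, so that $\|y_*-F_j(x)\|\leq7\|y\|$. As long as the current value is at distance more than $1$ from $y_*$, apply \eqref{move} to the vector of length $1/4$ pointing towards $y_*$. Each step reduces the distance by at least $1/8$. After $n\leq56\|y\|$ steps we reach a point $(j+n,x')$ with $\|F(j+n,x')-y_*\|\leq1$. Its distance from $(t,x)$ is at most $13n+1\leq1000\|y\|$.
\end{proof}

Adding up rescaled copies of $F$ takes care of the small scales.

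\begin{theorem}\label{c0uniform}
Let $Y$ be a separable Banach space and let $\psi:(0,\infty)\to[1,\infty)$ be nonincreasing, with $\psi(r)\to\infty$ as $r\to0$. There is a Lipschitz mapping $G:c_0\to Y$ such that
$$B(G(x),r)\subset G\big(B(x,r\psi(r))\big)\qquad(x\in c_0,\ r>0).$$
In particular, $Y$ is a uniform quotient of $c_0$.
\end{theorem}

\begin{proof}
Choose $\epsilon_i>0$, $i\geq0$, with $\epsilon_{i+1}\leq\epsilon_i/4$ and $\psi(\epsilon_i)\geq2^{i+1}$. With $F$ and $C$ as in Theorem \ref{c0coarse}, the mapping $G_i(u)=\epsilon_iF(2^{-i}u/\epsilon_i)$ is $10\cdot2^{-i}$-Lipschitz, vanishes at $0$, and satisfies \eqref{Q2} with constants $2^iC$ and $\epsilon_i$. Thus $G(x)=\sum_{i\geq0}G_i(x_i)$ is Lipschitz on $c_0(c_0)$.

Let $\|y\|\leq r$, and let $i$ be the least index with $\epsilon_i<r$. Then $2^i\leq\psi(r)$. Moving $x_i$ by at most $2^iCr$, we add $y$ to the value of $G$ up to an error of norm at most $\epsilon_i$. For $l=i+1,i+2,\dots$ in turn, we reduce the error from $\epsilon_{l-1}$ to $\epsilon_l$ by moving $x_l$ by at most
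$$2^lC\epsilon_{l-1}\leq2^{i+1}Cr\cdot2^{-(l-1-i)}.$$
These displacements tend to zero, so we obtain $x'\in c_0(c_0)$ with $G(x')=G(x)+y$ and $\|x'-x\|\leq2Cr\psi(r)$. The mapping $x\mapsto G(2Cx)$ is as required. For the last assertion take $\psi(r)=\max\{1,r^{-1/2}\}$.
\end{proof}

\begin{corollary}
If $c_0$ is a coarse (resp.\ uniform) quotient of a Banach space $X$, then so is every separable Banach space.
\end{corollary}

\begin{remark}
Since $\ell_2$ is a uniform quotient of $c_0$, Theorem \ref{main} is false without a hypothesis on $X$. Since $\ell_1$ is one as well, having an equivalent asymptotically uniformly smooth norm does not pass to uniform quotients, although it is invariant under uniform homeomorphisms \cite{GKL2}. We have not been able to decide whether Theorem \ref{main} holds for all reflexive $X$.
\end{remark}

\section{Lipschitz quotients of $c_0$}

A bounded $\psi$ in Theorem \ref{c0uniform} would make $G$ a Lipschitz quotient mapping. We show that this is possible only when $Y$ is already a linear quotient of $c_0$. We need three known results.

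\begin{enumerate}
\item[(A)] (Preiss \cite{Preiss}) If $g$ is a real Lipschitz function on a space with separable dual, then $\Lip(g)$ is the supremum of $\|g'(z)\|$ over the points $z$ of Fr\'echet differentiability of $g$.
\item[(B)] (Lindenstrauss and Preiss \cite{LP}) Countably many real Lipschitz functions on $c_0$ have a common point of Fr\'echet differentiability.
\item[(C)] (Godefroy, Kalton and Lancien \cite[Theorem 2.4]{GKL1}) Let $Y$ be separable and $0<c\leq1$. Suppose that $\limsup\|y^*+y_n^*\|\geq\|y^*\|+c\limsup\|y_n^*\|$ for all $y^*\in Y^*$ and all weak$^*$ null sequences $(y_n^*)$. Then $Y$ is isomorphic to a subspace of $c_0$.
\end{enumerate}

Let $P_N$ denote the projection of $c_0$ onto the first $N$ coordinates. The next lemma uses the renorming of \cite{GKL1}, with the argument of Lemma \ref{lift} replacing the Gorelik principle.

\begin{lemma}\label{subc0}
A Lipschitz quotient $Y$ of $c_0$ is isomorphic to a subspace of $c_0$.
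\end{lemma}

\begin{proof}
Let $f:c_0\to Y$ satisfy \eqref{Q1} and \eqref{Q2} with $K=0$. Then $Y$ is separable. Put $|y^*|=\Lip(y^*\circ f)$. This norm is weak$^*$ lower semicontinuous and $\|y^*\|/C\leq|y^*|\leq L\|y^*\|$, so it is the dual of an equivalent norm on $Y$. By (C), it suffices to prove that
\begin{equation}\label{KK}
\limsup|y^*+y_n^*|\geq|y^*|+\lambda/C
\end{equation}
whenever $(y_n^*)$ is weak$^*$ null and $\|y_n^*\|\to\lambda$.

Let $\epsilon>0$. By (A), $y^*\circ f$ has at some point $z$ a Fr\'echet derivative $x^*$ with $\|x^*\|>|y^*|-\epsilon$. Choose $N$ and $v=P_Nv\in B_{c_0}$ with $x^*(v)>|y^*|-\epsilon$ and $\|x^*-P_N^*x^*\|<\epsilon$. Choose $\tau>0$ with
$$|y^*(f(z+\tau h)-f(z))-\tau x^*(h)|\leq\epsilon\tau\qquad(\|h\|\leq2).$$
Take $y_n\in Y$ with $\|y_n\|\leq1/C$ and $y_n^*(y_n)\to\lambda/C$. There are $w_n\in B_{c_0}$ such that $z_n=z+\tau w_n$ satisfies $f(z_n)=f(z)+\tau y_n$. Passing to a subsequence, assume that $P_Nw_n\to w$, and put $b=z+\tau(w-v)$. Then $z_n-b=\tau(v+w_n-w)$, so $\limsup\|z_n-b\|\leq\tau$. Moreover,
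\begin{align*}
\liminf y^*(f(z_n)-f(b))&\geq\tau(|y^*|-4\epsilon),\\
\lim y_n^*(f(z_n)-f(b))&=\tau\lambda/C.
\end{align*}
Adding these and letting $\epsilon\to0$ gives \eqref{KK}.
\end{proof}

\begin{theorem}\label{c0lip}
Every Banach space that is a Lipschitz quotient of $c_0$ is isomorphic to a linear quotient of $c_0$.
\end{theorem}

\begin{proof}
By Lemma \ref{subc0} we may assume that the space $Y$ in question is a subspace of $c_0$. Let $f:c_0\to Y$ satisfy \eqref{Q1} and \eqref{Q2} with $K=0$, and let $e_n^*\in B_{Y^*}$ be the restrictions to $Y$ of the coordinate functionals. The sequence $(e_n^*)$ is weak$^*$ null. By the Hahn--Banach theorem, every $y^*\in Y^*$ can be written as
\begin{equation}\label{rep}
y^*=\sum_n\alpha_ne_n^*\quad\text{with}\quad\sum_n|\alpha_n|=\|y^*\|.
\end{equation}
By (B) and a translation, we may assume that all $e_n^*\circ f$ are Fr\'echet differentiable at $0$. Since $\Lip(y^*\circ f)\leq L\|y^*\|$, so is $y^*\circ f$ for every $y^*\in Y^*$. Denote its derivative by $Jy^*\in\ell_1$. The mapping $J$ is linear, and \eqref{Q1} and \eqref{Q2} give
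$$\|y^*\|/C\leq\|Jy^*\|\leq L\|y^*\|.$$
The operator $J$ need not be an adjoint, so we approximate it by adjoints.

Fix $k$ and $r>0$. For $x\in P_kc_0=\ell_\infty^k$, let $\phi(x)$ be the mean of $f(x+u)$ over the cube $u\in[-r,r]^k$. Then $\phi:\ell_\infty^k\to Y$ is $L$-Lipschitz. It is continuously differentiable, since its $i$th partial derivative is $1/(2r)$ times the difference of the means over the faces $u_i=r$ and $u_i=-r$. The operator $T=\phi'(0)P_k:c_0\to Y$ has finite rank and norm at most $L$. The formula for the partial derivatives shows that $T^*y^*\to P_k^*Jy^*$ as $r\to0$, for each $y^*$. Taking $r=r_k$ small enough, we obtain finite rank operators $T_k:c_0\to Y$ with $\|T_k\|\leq L$ and $\|T_k^*e_n^*-Je_n^*\|\to0$ as $k\to\infty$, for every $n$. Hence $T_k^*y^*\to Jy^*$ in norm for all $y^*\in Y^*$.

For fixed $k$ we have $\|T_k^*e_n^*\|\to0$ as $n\to\infty$. So, after passing to a subsequence of $(T_k)$, there are integers $0=n_0<n_1<\cdots$ such that
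$$\|T_k^*e_n^*-Je_n^*\|\leq2^{-k}\quad(n\leq n_{k-1}),\qquad\|T_k^*e_n^*\|\leq2^{-k}\quad(n>n_k).$$
Put $T_0=0$ and $U_k=T_k-T_{k-1}$. If $n_{l-1}<n\leq n_l$, then $T_k^*e_n^*$ is within $2^{-k}$ of $0$ for $k<l$ and within $2^{-k}$ of $Je_n^*$ for $k>l$. Therefore $\sum_k\|U_k^*e_n^*\|\leq3L+2$. By \eqref{rep} and the identity $\sum_kU_k^*y^*=Jy^*$,
$$\|y^*\|/C\leq\sum_k\|U_k^*y^*\|\leq(3L+2)\|y^*\|\qquad(y^*\in Y^*).$$
The second inequality shows that $U((x_k))=\sum_kU_kx_k$ defines a bounded operator from $c_0(c_0)$ into $Y$. The first shows that $U^*$ is bounded below, so $U$ is onto.
\end{proof}

Dutrieux \cite{Du} proved the following under the assumption that $Y^*$ has the approximation property. The general case is recorded as an open question in \cite{GLZ}.

\begin{corollary}
If a Banach space $Y$ is Lipschitz isomorphic to a linear quotient of $c_0$, then $Y$ is isomorphic to a linear quotient of $c_0$.
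\end{corollary}

\begin{proof}
The composition of the linear quotient mapping with the Lipschitz isomorphism is a Lipschitz quotient mapping from $c_0$ onto $Y$.
\end{proof}

\end{document}
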